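\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\F}{\mathbf F_2}
\newcommand{\PP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\dA}{\widetilde{\mathcal A}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\BU}{\mathrm{BU}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\wt}{\mathrm{wt}}
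\newcommand{\un}{\mathbf 1}

\title{The Wu relations in real algebraic geometry are complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all the relations between Chern classes and Galois cohomology
classes that hold on every smooth real algebraic variety of dimension $n$
without real points, both modulo $2$ and integrally: they are those found by
Benoist and Wittenberg. In particular, we compute the smallest power of the
class $\omega$ that vanishes on all such varieties. The examples we construct
have function fields of high level. They show that Hilbert's 17th problem in
$n$ variables requires at least $n+2^r$ squares whenever $2^r<n$.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to prove that the relations between tautological
classes constructed by Benoist and Wittenberg \cite{BW} are the only ones (see
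\S\ref{introrel}). This brings their vanishing theorem for the powers of
$\omega$ to its optimal form (see \S\ref{introtop}). It also leads to new lower
bounds for levels of real function fields and for the number of squares in
Hilbert's 17th problem (see \S\ref{introsq}).

\subsection{Relations between tautological classes}
\label{introrel}

Set $G=\mathrm{Gal}(\CC/\R)$. Let $M$ be a stably complex $G$-manifold of
dimension $n$ with $M^G=\varnothing$ (see \S\ref{notation}), such as $X(\CC)$
for a smooth real variety $X$ of dimension $n$ with $X(\R)=\varnothing$. It
carries a class $\omega\in H^1_G(M,\Z(1))$, which comes from the cohomology of
$G$, and Kahn's Chern classes $c_i\in H^{2i}_G(M,\Z(i))$. One can therefore
evaluate on $M$ the elements of the rings
\[
\bigoplus_{j\in\Z/2}H^*_G(\BU,\Z(j))=\Z[\omega,c_1,c_2,\dots]/(2\omega)
\quad\text{and}\quad
H:=H^*_G(\BU,\F)=\F[\omega,c_1,c_2,\dots]
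\]
(see \cite{Kahn} and \cite[\S2.5]{BW}). We ask which of them vanish on every
$M$. Only degrees $\leq 2n$ are of interest, as $M/G$ has no cohomology in
higher degrees.

\subsubsection{The Wu relations}

The mod $2$ Steenrod algebra $\cA$ acts on $H$ on the right, in a way that
depends on $n$ (see \S\ref{parthom}). Let $H_{(n)}\subset H$ be the image of
$H^*_G(\BU,\Z(n))$. Let $R^l_k\subset\cA$ consist of the operations of degree
$l$ that send the universal class of $K(\F,k)$ to the reduction of an integral
torsion class. Let $\beta_{\Z(j)}\colon H\to H^{*+1}_G(\BU,\Z(j))$ be the
Bockstein map. Benoist and Wittenberg \cite[Theorems 3.2 and 3.8]{BW} proved
that the elements of
\begin{align}
K_n&=\sum_{l>k\geq0}\big(H^{2n-k-l}\big)\Sq^l
   +\sum_{k,l\geq0}\big(H^{2n-k-l}_{(n)}\big)R^l_k,\label{Kn}\\
K_{\Z(j),n}&=\beta_{\Z(j)}\Big(K_n+\sum_{k,l\geq0}
   \big(H_{(n)}^{2n-2^{l+1}k}\big)\Sq^{2^lk}\cdots\Sq^{2k}\Sq^k\Big)\label{KnZ}
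\end{align}
vanish on every $M$, compact or not. They asked whether there are further
relations, and whether algebraic varieties satisfy more relations than stably
complex $G$-manifolds do \cite[Questions 3.1, 3.4, 3.9 and 3.10]{BW}. It was
not known whether $K_n$ is stable under multiplication by $H$ in degrees
$\leq2n$. The non-equivariant counterparts of these questions were settled by
Brown and Peterson \cite{BP1,BP2}.

\subsubsection{Completeness modulo \texorpdfstring{$2$}{2}}

Write $\alpha(m)$ for the sum of the binary digits of $m$, and set
\[
e(n)=\begin{cases}2n+1&\text{if $n+1$ is a power of $2$,}\\
2n+1-\alpha(n+1)&\text{otherwise.}\end{cases}
\]
If $\pi$ is a partition, let $|\pi|$ be the sum of its parts, and let $\|\pi\|$
be $|\pi|$ plus the number of its parts of the form $2^i-1$. Let
$s_\pi\in\F[c_1,c_2,\dots]$ be the corresponding monomial symmetric function of
the Chern roots.

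\begin{thm}[see \S\ref{parmod2}]
\label{thmod2}
For $P\in H$ homogeneous of degree $\leq2n$, the following are equivalent:
\begin{enumerate}[(i)]
\item $P\in K_n$;
\item $P$ vanishes on all stably complex $G$-manifolds of dimension $n$ without
fixed points;
\item $P$ vanishes on all smooth projective real varieties of dimension $n$
without real points.
\end{enumerate}
Moreover, the classes $\omega^es_\pi$ with $\|\pi\|\leq n$ and
$0\leq e<e(n-\|\pi\|)$ form a basis of $H^{\leq2n}/K_n$.
\end{thm}

\subsubsection{Completeness with integral coefficients}

The integral relations turn out to be governed by the mod $2$ ones.

\begin{thm}[see \S\ref{parint}]
\label{thint}
For $P\in H^i_G(\BU,\Z(j))$ with $i\leq2n$, the following are equivalent:
\begin{enumerate}[(i)]
\item $P\in K_{\Z(j),n}$;
\item $P$ vanishes on all stably complex $G$-manifolds of dimension $n$ without
fixed points;
\item $P$ vanishes on all smooth projective real varieties of dimension $n$
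without real points;
\item $P$ is divisible by $\omega$ and its reduction modulo $2$ belongs to $K_n$.
\end{enumerate}
\end{thm}

\subsubsection{About the proofs}

As Brown and Peterson did, we compare an upper bound on the size of
$H^{\leq 2n}/K_n$ with a supply of examples. The upper bound rests on a total
Steenrod operation with coefficients involving $\omega$, of which all the Chern
classes are eigenvectors. It is modelled on the Milnor operations in equivariant
and in motivic cohomology \cite{HK,Voevodsky}, but we only use ordinary
cohomology. The examples are obtained from hypersurfaces in products of
Godeaux--Serre varieties. The outcome is a description of the dual of
$H^{\leq2n}/K_n$ that is explicit enough to compute the Bockstein on it, which
yields Theorem \ref{thint}.

\subsection{Applications to the topology of \texorpdfstring{$X(\CC)$}{X(C)}}
\label{introtop}

When $n+1$ is not a power of $2$, Benoist and Wittenberg showed that
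$\omega^{2n-1}=0$ \cite[Theorems 1.4 and 4.11]{BW}. They lowered this exponent
by one for $n=6$ \cite[Proposition 4.8]{BW}. We find the best exponent in every
dimension.

\begin{thm}[see \S\ref{paromega}]
\label{thomega}
Fix $n\geq1$.
\begin{enumerate}[(i)]
\item If $M$ is a stably complex $G$-manifold of dimension $n$ with
$M^G=\varnothing$, then $\omega^{e(n)}=0$ in $H_G^{e(n)}(M,\Z(e(n)))$.
\item There is a smooth projective geometrically irreducible real variety $X$ of
dimension $n$ with $X(\R)=\varnothing$ such that $\omega^{e(n)-1}\neq0$ in
$H^{e(n)-1}_G(X(\CC),\F)$.
\end{enumerate}
\end{thm}

Assertion (i) gives a positive answer to both parts of \cite[Questions 5.5]{BW}.
Assertion (ii) was known for almost complex manifolds \cite[Theorem 5.4]{BW}.
Among algebraic varieties, no example better than the anisotropic quadrics was
known, and (ii) answers \cite[Question 5.2]{BW}: it provides a fivefold with
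$\omega^8\neq0$, whereas $\omega^7=0$ on the anisotropic quadric fivefold.

\subsection{Applications to sums of squares}
\label{introsq}

The \emph{level} $s(K)$ of a field $K$ is the least number of squares in $K$
with sum $-1$; when finite, it is a power of $2$ \cite{Pf65}. Let $X$ be an
irreducible smooth real variety of dimension $n$ with $X(\R)=\varnothing$.
Pfister \cite{Pf67} proved that $s(\R(X))\leq2^n$. The highest level known to
occur was the largest power of $2$ not exceeding $n+2$ (see
\cite[Proposition 7.18]{BW}).

\begin{thm}[see \S\ref{parlevel}]
\label{thlevel}
If $n\geq2^r\geq2$, there is a smooth projective geometrically irreducible real
variety $X$ of dimension $n$ with $X(\R)=\varnothing$ and $s(\R(X))\geq2^{r+1}$.
\end{thm}

The \emph{Pythagoras number} $p(K)$ is the least $p$ such that every sum of
squares in $K$ is a sum of $p$ squares. For $n\geq2$, one has
$n+2\leq p(\R(x_1,\dots,x_n))\leq2^n$, by the theorems of Cassels
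\cite{Cassels}, Cassels--Ellison--Pfister \cite{CEP} and Pfister \cite{Pf67}.
To our knowledge, this lower bound had not been improved since 1971. The next
theorem improves it for every $n\geq5$.

\begin{thm}[see \S\ref{parH17}]
\label{thpyth}
If $n>2^r\geq2$, then $p(\R(x_1,\dots,x_n))\geq n+2^r$.
\end{thm}

This bound is always at least $3n/2$ for the best choice of $r$, and it equals
$2n-1$ when $n=2^r+1$. Theorems \ref{thlevel} and \ref{thpyth} remain linear in
$n$. They do not decide whether Pfister's bounds are optimal, for any $n\geq3$.

\subsection{Organization of the text}

Section \ref{secprelim} sets up the formalism of Steenrod operations that we
need. In Section \ref{secforms}, we bound the space of linear forms that vanish
on $K_n$. Section \ref{secexamples}, which is independent of the previous two,
constructs the algebraic examples. Theorems \ref{thmod2}, \ref{thint} and
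\ref{thomega} are proved in Section \ref{seccomplete}. Section \ref{seclevel},
on sums of squares, depends only on Section \ref{secexamples}.

\subsection{Notation and conventions}
\label{notation}

As in \cite[\S2.2]{BW}, a \emph{stably complex $G$-manifold of dimension $n$} is
a $\mathcal C^\infty$ $G$-manifold $M$ of real dimension $2n$, together with a
complex structure on some $TM\oplus\CC^k$ for which $G$ acts antilinearly.
Equivariant cohomology is Borel cohomology, and $\Z(j)$ is $\Z$ with complex
conjugation acting by $(-1)^j$. From now on, coefficients are in $\F$ unless
otherwise indicated.

If $S=(s_i)$ is a finitely supported sequence of nonnegative integers, we set
$|S|=\sum s_i$ and $\wt(S)=\sum2^is_i$. Note that $|S|\geq\alpha(\wt(S))$, with
equality only if $S$ is the binary expansion of $\wt(S)$. We call $S$
\emph{even} if all the $s_i$ are even. The sequence with a single $1$ in
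position $i$ is denoted by $\un_i$. Sequences called $S$ or $S'$ are indexed by
$i\geq0$, and those called $R$ or $R'$ by $i\geq1$. Finally,
$\delta(b)=2b-\alpha(b)$; this function is strictly increasing and
superadditive.

\section{Preliminaries on Steenrod operations}
\label{secprelim}

We fix $n\geq0$. In this section, we reformulate the relations given by the
first summand of~\eqref{Kn}.

\subsection{Thom modules}
\label{parthom}

Let $\chi$ be the antipode of $\cA$ and $\Sq(R)$ the Milnor basis
\cite{Milnor58}. The Milnor primitives, given by $Q_0=\Sq^1$ and
$Q_i=\Sq^{2^i}Q_{i-1}+Q_{i-1}\Sq^{2^i}$, are derivations of odd degree, and
$Q_i(x)=x^{2^{i+1}}$ for a cohomology class $x$ of degree $1$. By an
\emph{$\dA$-module}, we mean a graded $\F[\omega]$-module with an action of
$\cA$ satisfying the Cartan formula.

Let $U$ be the Thom class, of degree $-2n$, of the opposite of the universal
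virtual $G$-equivariant complex bundle of rank $n$. Then $HU$ is an
$\dA$-module, and the right action of $\cA$ on $H$ is defined by
$((P)a)U=\chi(a)(PU)$ \cite[\S2.6, \S3.1]{BW}. Similarly, let $u$ be the Thom
class, of degree $-n$, of the opposite of the universal virtual real bundle of
rank $n$ on $\BO$.

A $G$-equivariant complex line bundle has total Stiefel--Whitney class
$1+\omega+c_1$ \cite[Proposition 2.2]{BW}. The splitting principle thus allows
us to compute Steenrod operations as follows. Let $\rho_1,\dots,\rho_r$ be
classes of degree $1$, with $r\gg0$, and let $\sigma$ be a symbol of degree $1$
on which $\cA$ acts trivially. Then the $w_i\in H^*(\BO)$ are the elementary
symmetric functions of the $\rho_i$, the $c_i$ are those of the
$\rho_i^2+\omega\rho_i$, and
\begin{equation}
\label{splitting}
u=\sigma^{r-n}\prod_i\rho_i^{-1},\qquad
U=(\omega\sigma)^{r-n}\prod_i(\rho_i^2+\omega\rho_i)^{-1}.
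\end{equation}

\subsection{Free unstable modules}

Let $\Gamma_k\subset H^*(K(\F,k))$ be the free unstable $\cA$-module on a class
$\iota=\iota_k$ of degree $k$. Sending $\iota$ to $x_1\cdots x_k$ identifies it
with the space of symmetric polynomials in $\F[x_1,\dots,x_k]$ that are additive
in each variable \cite[\S1.6]{Schwartz}. The next lemma is classical.

\begin{lem}
\label{lemann}
The annihilator of $\iota_k$ in $\cA$ is $\sum_{l>k}\cA\,\Sq^l$.
\end{lem}

\begin{proof}
We must see that the quotient by this left ideal, with its generator placed in
degree $k$, is unstable. It is enough to show that if $y$ has degree $d$ and
$\Sq^by=0$ for all $b>d$, then $\Sq^{c-b}\Sq^by=0$ whenever $c-b>b+d$. By the
Adem relations in the form of \cite{BM}, the polynomial
$\sum_{b\leq d}(s^2+st)^{c-b}t^{2b}\,\Sq^{c-b}\Sq^by$ is symmetric in $s$ and
$t$. It is divisible by $s^{c-d}$, hence by $t^{c-d}$. As
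$(s^2+st)^{c-b}t^{2b}$ has $t$-adic valuation $2b$, the terms with $2b<c-d$
vanish.
\end{proof}

\subsection{Invariant forms}
\label{parinv}

An \emph{invariant form} on an $\dA$-module $\cT$ is a linear form $\ell$ on
$\cT^0$ that vanishes on $\Sq^i(\cT^{-i})$ for all $i>0$. On products, it
satisfies $\ell(z\cdot a(z'))=\ell(\chi(a)(z)\cdot z')$ for $a\in\cA$. If $z$
has degree $d\leq0$, we write $\ell(z)$ for $\ell(\omega^{-d}z)$.

Set $\cT_k=HU\otimes\Gamma_k$. By Lemma \ref{lemann}, the formula
\begin{equation}
\label{lambdaell}
\ell(PU\cdot a(\iota))=\lambda((P)a)
\end{equation}
defines a bijection between the invariant forms $\ell$ on $\cT_k$ and the linear
forms $\lambda$ on $H^{2n-k}$ that vanish on $(H^{2n-k-l})\Sq^l$ for all $l>k$.

Consider the $\dA$-modules $\cR=\sigma\F[\omega^{\pm1}]$ and
$\overline\cR=\cR/\sigma\F[\omega]$. The nonzero linear form on
$\cR^0=\overline\cR{}^0$ is invariant, as $\binom{-1-i}{i}$ is even for $i>0$.
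For any invariant form $\ell$ on $\cT$, the $\F[\omega]$-linear map
\[
\cT\to\overline\cR,\qquad z\mapsto\ell(z)\,\sigma\omega^{\deg(z)-1}
\]
is $\cA$-linear. Indeed, the identity
$\ell(\omega^ia(z))=\ell(\chi(a)(\omega^i)z)$ holds both in $\cT$ and in
$\overline\cR$. Thus, invariant forms on $\cT$ are the same as morphisms of
$\dA$-modules $\cT\to\overline\cR$. Likewise, invariant forms on
$\cT[\omega^{-1}]$ are the same as morphisms $\cT\to\cR$. In particular,
\begin{equation}
\label{ellSq}
\ell(\Sq^iz)=\binom{d-1}{i}\ell(z)\qquad\text{if $\deg(z)=d$ and $d+i\leq0$.}
\end{equation}

\subsection{A total operation}
\label{parPhi}

Let $t$ be a variable of degree $0$, and set $t_b=t^b\omega^{-\delta(b)}$. As
$\delta$ is superadditive, $\Lambda=\prod_{b\geq0}\F[\omega]t_b$ is a subring of
$\F[\omega^{\pm1}][[t]]$. Put $v=x^2+\omega x$ and
\[
f(x)=x+\sum_{i\geq0}t_{2^i}v^{2^i}=\sum_{i\geq0}f_ix^{2^i},
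\]
so that $f_0=1+t$ and $f_i=t_{2^{i-1}}+\omega^{2^i}t_{2^i}$ for $i\geq1$. Since
$t_{2^i}^2=\omega t_{2^{i+1}}$, we have
\begin{equation}
\label{fv}
f(\omega)=\omega,\qquad f(x)^2+\omega f(x)=(1+t)v.
\end{equation}
For an element $z$ of degree $d$ of an $\dA$-module $\cT$, define
\[
\Phi(z)=\sum_Rf_0^{\,d-|R|}f_1^{r_1}f_2^{r_2}\cdots\,\Sq(R)(z)
=\sum_{b\geq0}D_b(z)\,t_b\ \in\ \prod_{b\geq0}\cT t_b.
\]
Here $D_b$ is a finite $\F[\omega]$-linear combination of Steenrod operations,
of degree $\delta(b)$, which depends on $d$. One has $D_0=1$ and
$D_{2^i}\equiv Q_i$ modulo $\omega$. By the coproduct formula for the $\Sq(R)$,
the operation $\Phi$ is multiplicative. It sends a cohomology class $x$ of degree
$1$ to $f(x)$, and $\sigma$ to $(1+t)\sigma$. By \eqref{splitting} and
\eqref{fv}, it is $\F[\omega]$-linear, it acts on $\cR$ by multiplication by
$1+t$, and
\begin{equation}
\label{eigen}
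\Phi(c_i)=(1+t)^ic_i,\qquad\Phi(U)=(1+t)^{-n}U.
\end{equation}

The $\cA$-module $HU/\omega HU$ is a shift of $H^*(\mathrm{MU})$. By Milnor's
theorem \cite[Theorem 2]{Milnor60}, it is a direct sum of copies of
$\cA/\sum_i\cA Q_i$, indexed by the partitions $\nu$ with no part of the form
$2^i-1$. The generators can be written $q_\nu U$, where
$q_\nu\in\F[c_1,c_2,\dots]$ has degree $2|\nu|$ and $q_\varnothing=1$. The
letter $\nu$ will always denote such a partition.

Setting $\omega=1$ identifies the degree $2m$ part of $\Gamma_k[\omega]$ with
$\Gamma_k^{\leq2m}$, and that of $\Gamma_k[\omega^{\pm1}]$ with $\Gamma_k$. An
invariant form $\ell$ on $\cT_k$ therefore has \emph{components}
\[
F_\nu\colon\Gamma_k^{\leq2m}\to\F,\qquad F_\nu(y)=\ell(q_\nu Uy),
\qquad\text{where }m=n-|\nu|.
\]

\begin{prop}
\label{propcomp}
Taking components is a bijection from the invariant forms on $\cT_k$ to the
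families of linear forms $F_\nu$ on $\Gamma_k^{\leq2m}$, where $m=n-|\nu|$, each
of which satisfies
\begin{equation}
\label{W}
F(D_by)=\binom{m+1}{b}F(y)
\end{equation}
for all $b\geq0$ and all homogeneous $y\in\Gamma_k[\omega]$ with
$\deg(y)+\delta(b)\leq2m$. In the same way, invariant forms on
$\cT_k[\omega^{-1}]$ correspond to families of linear forms on $\Gamma_k$ that
satisfy \eqref{W} for all $b$ and $y$.
\end{prop}

\begin{proof}
Let $H'$ be the $\dA$-module with generators $g_\nu$ of degree $2|\nu|-2n$ and
with relations the coefficients of the equations
$\Phi(g_\nu)=(1+t)^{|\nu|-n}g_\nu$. By \eqref{eigen}, there is a morphism
$H'\to HU$ sending $g_\nu$ to $q_\nu U$. The relations imply that
$Q_ig_\nu\in\omega H'$, so this morphism is bijective modulo $\omega$, by
Milnor's theorem. Both modules are bounded below and $HU$ has no
$\omega$-torsion, so it is bijective.

A morphism $\cT_k\to\overline\cR$ amounts to a morphism from $HU$ to the
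$\dA$-module $\mathrm{Hom}_{\F[\omega]}(\Gamma_k[\omega],\overline\cR)$. By the
above presentation, it amounts to a family of $\F[\omega]$-linear maps
$\psi_\nu\colon\Gamma_k[\omega]\to\overline\cR$ of degree $-2m$ with
$\Phi(\psi_\nu)=(1+t)^{-m}\psi_\nu$. Explicitly,
$\psi_\nu(y)=F_\nu(y)\sigma\omega^{\deg(y)-2m-1}$. By multiplicativity,
$\Phi(\psi_\nu)(\Phi y)=\Phi(\psi_\nu(y))=(1+t)\psi_\nu(y)$, and the
$\Lambda$-linear extension of $\Phi$ is bijective as $D_0=1$. The condition on
$\psi_\nu$ is therefore equivalent to
$\psi_\nu(\Phi y)=(1+t)^{m+1}\psi_\nu(y)$ for all $y$. The coefficient of $t_b$
in this identity is \eqref{W}. Replacing $\overline\cR$ with $\cR$ proves the
last assertion.
\end{proof}

\section{Linear forms that vanish on the Wu relations}
\label{secforms}

For $k\geq0$, let $V_k$ be the space of linear forms on $H^{2n-k}$ that vanish
on $K_n\cap H^{2n-k}$. With $\lambda\in V_k$, we associate its invariant form
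$\ell$ and its components $F_\nu$. In this section, we list the possibilities
for the $F_\nu$.

\subsection{Coordinates}
\label{parcoord}

The $\F[\omega]$-module $\Gamma_1[\omega]$ has basis $x,v,v^2,v^4,\dots$. Hence
$\Gamma_k[\omega]$ has a basis $(y_{p,S})_{p+|S|=k}$, where $y_{p,S}$ is the sum
of the distinct pure tensors having $p$ factors equal to $x$ and $s_i$ factors
equal to $v^{2^i}$. Its degree is $p+2\wt(S)$.

Set $\omega=1$, and let $h,\eta_0,\eta_1,\dots$ be the linear forms on
$\Gamma_1$ dual to $x,v,v^2,\dots$. A homogeneous polynomial
$F=\sum F_{p,S}h^p\eta^S$ of degree $k$ defines a linear form on symmetric
tensors, with $F(y_{p,S})=F_{p,S}$. We call $p+2\wt(S)$ the \emph{order} of
$h^p\eta^S$. The order of $F$ is the least order of its monomials, and a
monomial achieving it is \emph{leading}. Linear forms on $\Gamma_k^{\leq2m}$ are
thus polynomials of degree $k$, taken modulo those of order $>2m$.

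By \eqref{fv}, composition with $\Phi$ is the substitution
\begin{equation}
\label{subst}
h\mapsto h,\qquad\eta_i\mapsto(1+t)^{2^i}\eta_i+t^{2^i}h.
\end{equation}
As $\delta$ is increasing, the conditions \eqref{W} for $y=y_{p,S}$ say that
$F(\Phi y)$ and $(1+t)^{m+1}F(y)$ agree modulo a certain power of $t$. Divide by
$(1+t)^{\wt(S)}$ and set $A=m+1-\wt(S)$. These conditions become
\begin{equation}
\label{Wcoord}
\sum_{\substack{\wt(S')=b\\|S'|\leq p}}\ \prod_i\binom{s_i+s_i'}{s_i'}
F_{p-|S'|,\,S+S'}=\binom AbF_{p,S}
\qquad\text{whenever }p+\delta(b)\leq2A-2.
\end{equation}

\subsection{The doubling map}

We now exploit the second summand of \eqref{Kn}. Let
\[
\Delta\colon H^*(\BO)u\otimes\Gamma_k\to\cT_k
\]
be the multiplicative map, doubling degrees, given by $w_i\mapsto c_i$,
$u\mapsto U$ and $x_i\mapsto x_i^2+\omega x_i$. For $y\in\Gamma_k$ of degree
$d$, one has $\Delta(y)=\sum_i\omega^{d-i}\Sq^iy$. If $z$ has degree $d$ and $T$
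is a variable, then
\begin{equation}
\label{SqDelta}
\sum_iT^i\,\Sq^i\Delta(z)=\sum_iT^{2i}(1+T\omega)^{d-i}\Delta(\Sq^iz).
\end{equation}
Indeed, both sides are multiplicative in $z$. By \eqref{splitting}, it suffices
to check this for a cohomology class of degree $1$ and for $\sigma$, with
$\Delta(\sigma)=\omega\sigma$, and this is immediate.

Fix $\lambda\in V_k$. Set $L(z)=\ell(\Delta(z))$ if $\deg(z)\leq0$, and $L(z)=0$
if $\deg(z)>0$.

\begin{lem}
\label{lemL}
Let $z\in H^*(\BO)u\otimes\Gamma_k$ have degree $1-A$, with $A\geq1$.
\begin{enumerate}[(i)]
\item If $L(z)=0$, then $L(\Sq^iz)=0$ for all $i$.
\item If $A$ is not a power of $2$, then $L(z)=0$.
\item If $A=2^{r+1}$ with $r\geq0$, then $L(z)=L(Q_rz)$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply $\ell$ to the coefficients of $T^0,\dots,T^{2A-2}$ in \eqref{SqDelta}, use
\eqref{ellSq}, and divide by $(1+T)^{1-A}$. This gives
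\[
\sum_iL(\Sq^iz)\Big(\frac{T^2}{1+T}\Big)^i\equiv(1+T)^{-A}L(z)\pmod{T^{2A-1}},
\]
whence (i). The left-hand side is invariant under the substitution
$1+T\mapsto(1+T)^{-1}$. If $L(z)\neq0$, it follows that $(1+T)^{2A}\equiv1$
modulo $T^{2A-1}$, which proves (ii).

If $A=2^{r+1}$, the right-hand side is $(1+T^A)L(z)$, so that
$L(\Sq^{2^r}z)=L(z)$. This is (iii) for $r=0$. For $r\geq1$, we get
$L(Q_{r-1}\Sq^{2^r}z)=L(z)$ by induction. On the other hand, $Q_{r-1}z$ has
degree $1-(2^r+1)$, so $L(\Sq^{2^r}Q_{r-1}z)=0$ by (ii) and (i). Adding these
two equalities proves (iii).
\end{proof}

\begin{prop}
\label{propN}
Let $\lambda\in V_k$, and let $\nu$ and $S$ be such that $|S|=k$ and
$\wt(S)\leq n-|\nu|$. Then $F_\nu(y_{0,S})=0$ in each of the following cases:
\begin{enumerate}[(i)]
\item $S$ is not even;
\item $\lambda$ vanishes on $(H_{(n)}^{2n-2k})\Sq^k$.
\end{enumerate}
\end{prop}

\begin{proof}
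Let $\cI\subset\Gamma_k$ be the graded subspace of those $y$ such that
$L(guy)=0$ for all homogeneous $g\in H^*(\BO)$. Let $\cI_0\supset\cI$ be defined
by the same condition, imposed only when $\deg(guy)=0$. By Lemma \ref{lemL}~(i),
the Cartan formula and induction on $i$, the space $\cI$ is stable under all the
$\Sq^i$. By Lemma \ref{lemL}~(ii) and (iii), and because the $Q_r$ are
derivations,
\begin{equation}
\label{I0I}
\text{if $y$ and all the $Q_ry$ belong to $\cI_0$, then $y\in\cI$.}
\end{equation}

Let $y\in\Gamma_k$ have degree $d$, and let $g$ have degree $n-d$. Let $y'$ be
the sum of the $\omega^{d-1-i}\Sq^iy$ over the even integers $0\leq i<d$. Then
$(\Sq^1+d\omega)y'$ equals $\Delta(y)$ if $d$ is odd, and $\Delta(y)+y^2$ if $d$
is even. As $\Sq^1\Delta(gu)=d\omega\Delta(gu)$ by \eqref{SqDelta}, the
vanishing of $\ell(\Sq^1(\Delta(gu)y'))$ reads
\begin{equation}
\label{toplevel}
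L(guy)=0\ \text{ if $d$ is odd},\qquad
L(guy)=\ell(\Delta(g)Uy^2)\ \text{ if $d$ is even}.
\end{equation}
In the second case, note that $\Delta(g)\in H_{(n)}$.

Thus $\cI_0$ contains the classes of odd degree. Let $y$ be such a class. The
class $(\Sq^1y)^2\in\Gamma_k$ lifts to an integral torsion class of $K(\F,k)$,
so it can be written $a(\iota)$ with $a\in R^l_k$. By \eqref{lambdaell},
\eqref{toplevel} and the definition of $K_n$, we get $\Sq^1y\in\cI_0$. The
$Q_r\Sq^1y$ have odd degree, so $Q_0y=\Sq^1y\in\cI$ by \eqref{I0I}. The formula
$Q_ry=\Sq^{2^r}Q_{r-1}y+Q_{r-1}\Sq^{2^r}y$ now shows, by induction on $r$, that
$Q_ry\in\cI$ for all $r$ and all $y$ of odd degree. By \eqref{I0I} again,
\emph{all classes of odd degree belong to $\cI$}.

Let $m_S\in\Gamma_k$ be the monomial symmetric function having $s_i$ exponents
equal to $2^i$. Then $y_{0,S}=\Delta(m_S)$, and $q_\nu$ is of the form
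$\Delta(g)$, so it suffices to prove that $m_S\in\cI$. If $s_0$ is odd, then
$m_S$ has odd degree. If $s_0$ is even and $s_i$ is odd, then
$m_S=Q_{i-1}(m_{S+\un_0-\un_i})$, and $m_{S+\un_0-\un_i}$ has odd degree. This
settles case (i). In case (ii), we have $\iota\in\cI_0$ by \eqref{toplevel}.
Either $\iota$ or all the $Q_r\iota$ have odd degree, so $\iota\in\cI$, and
$\cI=\Gamma_k$.
\end{proof}

\subsection{The space of possible components}
\label{parE}

For $m\geq0$, let $\cE_k^m$ be the space of linear forms $F$ on
$\Gamma_k^{\leq2m}$ that satisfy \eqref{W} and have $F_{0,S}=0$ whenever $S$ is
not even. Propositions \ref{propcomp} and \ref{propN} provide an injection
\begin{equation}
\label{inj}
V_k\hookrightarrow\bigoplus_{|\nu|\leq n}\cE_k^{n-|\nu|}.
\end{equation}
To describe its target, we introduce
\[
\theta_i=h+\eta_i\quad(i\geq0),\qquad
\mu_i=\theta_{i-1}^2+h\theta_i=\eta_{i-1}^2+h\eta_i\quad(i\geq1).
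\]
Give $h$ weight $0$ and $\theta_i$ weight $2^i$, so that $\mu_i$ has weight
$2^i$. The substitution \eqref{subst} multiplies a polynomial of weight $w$ by
$(1+t)^w$. Let $\cP_k^m\subset\F[h,\theta_0,\theta_1,\dots]$ be the subspace of
polynomials of degree $k$ and weight $m+1$. Its elements satisfy \eqref{W} for
\emph{all} $b$ and $y$.

Let $\Theta_A$ be the product of the $\theta_i$ such that $2^i$ occurs in the
binary expansion of $A$. As $\mu_i\equiv\theta_{i-1}^2$ modulo $h$, a basis of
$\cP^m_k$ is given by the
\[
B_{R,A,p}=\mu^R\,\Theta_A\,h^{p-\alpha(A)},\qquad
\wt(R)+A=m+1,\quad2|R|+p=k,\quad p\geq\alpha(A).
\]
The polynomial $B_{R,A,p}$ has a unique leading monomial, namely
\begin{equation}
\label{leading}
h^p\prod_{i\geq1}\eta_{i-1}^{2r_i},\qquad\text{of order }2m-(2A-2-p).
\end{equation}
These monomials are pairwise distinct.

\begin{prop}
\label{propbasis}
The following elements form a basis of $\cE_k^m$:
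\begin{enumerate}[(a)]
\item the $B_{R,A,p}\in\cP^m_k$ with $p\leq2A-2$;
\item the $\mu^R$ such that $2|R|=k$ and $A:=m+1-\wt(R)$ is a power of $2$.
\end{enumerate}
\end{prop}

\begin{proof}
An element of type (a) satisfies \eqref{W}, and its monomials not involving $h$
have order $2m+2$. So it lies in $\cE_k^m$. For $F=\mu^R$ of type (b), the only
monomial not involving $h$ has even exponents. Moreover,
$F(\Phi y)=(1+t)^{\wt(R)}F(y)$ agrees with $(1+t)^{m+1}F(y)$ modulo $t^A$. If
$F(y)=0$, both vanish. If not, $\deg(y)\geq2\wt(R)$, and \eqref{W} only concerns
those $b$ with $\delta(b)\leq2A-2<\delta(A)$. Hence $\mu^R\in\cE_k^m$. Its
leading monomial is \eqref{leading} with $p=0$.

The listed elements have distinct leading monomials, of order $\leq2m$. It
remains to show that any leading monomial $h^p\eta^S$ of a nonzero
$F\in\cE_k^m$ is one of them. Set $A=m+1-\wt(S)$, so that $p\leq2A-2$.

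Suppose that some $s_i$ is odd. We may apply \eqref{Wcoord} to $(p+1,S-\un_i)$
with $b=2^i$, since $p+1+\delta(2^i)\leq2(A+2^i)-2$. The term $S'=\un_i$
contributes $F_{p,S}$. All the other terms, on both sides, are coefficients of
monomials of lower order, so they vanish. This is absurd. Hence $S$ is even.

Suppose that $\alpha(A)\geq p+2$. Let $b$ be the sum of $p+1$ of the powers of
$2$ occurring in $A$. Then $\binom Ab$ is odd and $p+\delta(b)=2b-1\leq2A-2$.
The sum in \eqref{Wcoord} is empty, so $F_{p,S}=0$, which is absurd.

Suppose that $\alpha(A)=p+1\geq2$. Let $b$ be the sum of $p$ of the powers of
$2$ occurring in $A$. Then $\binom Ab$ is odd and $p+\delta(b)=2b\leq2A-2$. The
sum in \eqref{Wcoord} has a single term, a multiple of $F_{0,S+S'}$ where $S'$
is the binary expansion of $b$. It vanishes since $S+S'$ is not even, which is
again absurd.

We conclude that either $p\geq\alpha(A)$, or $p=0$ and $\alpha(A)=1$.
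\end{proof}

\begin{cor}
\label{corcount}
The dimension of the target of \eqref{inj} is the number of pairs $(e,\pi)$ with
$e+2|\pi|=2n-k$, $\|\pi\|\leq n$ and $0\leq e<e(n-\|\pi\|)$.
\end{cor}

\begin{proof}
Set $e=2A-2-p$, with $p=0$ in type (b). Taken together, the conditions in (a)
and (b) say that $A\geq1$ and $0\leq e<e(A-1)$. Let $\pi$ be obtained from $\nu$
by adding $r_i$ parts equal to $2^i-1$, for each $i$. Then
$\|\pi\|=|\nu|+\wt(R)=n+1-A$ and $e+2|\pi|=2n-k$. The map
$(\nu,R,A,p)\mapsto(e,\pi)$ is the required bijection.
\end{proof}

\section{Algebraic examples}
\label{secexamples}

The almost complex manifolds of \cite[Theorem 5.4]{BW} are hypersurfaces that
separate a product of real projective spaces from the rest of a fixed locus. We
carry out such a construction inside an algebraic variety, and use \'etale
double covers to detect the powers of $\omega$. A related duality argument is
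applied by Benoist and Lerbet \cite[\S\S2.4--2.5]{BL} to products of an Enriques
surface and elliptic curves.

\subsection{Godeaux--Serre varieties}

The next lemma is a real form of the construction of \cite{Serre}. Recall that
$H^*_G(N)=H^*(N)[\omega]$ if $G$ acts trivially on $N$.

\begin{lem}
\label{lemGS}
For $m\geq1$, there exist a smooth projective geometrically irreducible variety
$Y_m$ of dimension $m$ over $\Q$, an \'etale double cover $Z_m\to Y_m$, and a
connected component $N_m\simeq\PP^m(\R)$ of $Y_m(\R)$, such that the class
$\xi_m\in H^1_G(Y_m(\CC))$ of the cover restricts to the generator of
$H^1(N_m)\subset H^1_G(N_m)$.
\end{lem}

\begin{proof}
Consider the involution $[x:y]\mapsto[-x:y]$ of $\PP^{2m+1}$, where
$x=(x_0,\dots,x_m)$ and $y=(y_0,\dots,y_m)$. In the chart $y_0=1$, the $m+1$
invariant quadrics
\[
x_0^2+\dots+x_m^2=y_0^2,\qquad y_0y_i=0\quad(1\leq i\leq m)
\]
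meet transversally. Their real intersection in this chart is a sphere
$\mathbf S^m$, on which the involution is antipodal. Let $Z_m$ be defined by a
small general perturbation of these equations among invariant quadrics with
rational coefficients. As invariant quadrics have no base points, $Z_m$ is a
smooth complete intersection of dimension $m$, and it avoids the fixed locus
$\PP^m\sqcup\PP^m$. By the implicit function theorem, $Z_m(\R)$ has a stable
connected component equivariantly diffeomorphic to $\mathbf S^m$. Let $Y_m$ be
the quotient of $Z_m$, and $N_m$ the image of this component. The preimage of
$N_m$ in $Z_m(\CC)$ is this sphere, on which $G$ acts trivially. This computes
$\xi_m|_{N_m}$.
\end{proof}

\subsection{Separating hypersurfaces}

\begin{prop}
\label{propsep}
Let $Y$ be a smooth projective geometrically irreducible real variety of
dimension $n+1\geq2$, and let $N$ be a connected component of $Y(\R)$. There is
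a smooth geometrically irreducible hypersurface $X\subset Y$ with
$X(\R)=\varnothing$ and with the following property. If $\xi\in H^k_G(Y(\CC))$,
with $k\leq n+1$, restricts to an element of $H^k(N)\subset H^k_G(N)$, then
\[
\int_{X(\CC)/G}\omega^{2n-k}\xi=\int_N\bar w_{n+1-k}(N)\,\xi,
\qquad\text{where }\bar w(N)=w(N)^{-1}.
\]
\end{prop}

\begin{proof}
Embed $Y$ in a projective space. By the Stone--Weierstrass theorem, there is a
form $f$, of some degree $4d>0$, that is negative on $N$ and positive on
$Y(\R)\setminus N$. After a small perturbation, its zero locus $X\subset Y$ is
smooth and geometrically irreducible, by Bertini's theorem. Let
$\varphi\in H^1_G(Y(\CC)\setminus X(\CC))$ be the class of the double cover
formed by the square roots of $f$ in $\mathcal O(2d)$. Along $Y(\R)$, this line
bundle has a nowhere vanishing real section. So $\varphi$ restricts to $\omega$
on $N$, and to $0$ on $Y(\R)\setminus N$.

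Remove from $Y(\CC)$ disjoint invariant open tubular neighbourhoods of $X(\CC)$
and of $Y(\R)$, and divide by $G$. We obtain a compact manifold, on whose
boundary the integral of $\varphi\,\omega^{2n-k}\xi$ vanishes. One part of this
boundary is a circle bundle over $X(\CC)/G$, and $\varphi$ is nonzero on its
fibres. It contributes $\int_{X(\CC)/G}\omega^{2n-k}\xi$. The other part is the
projectivized tangent bundle of $Y(\R)$, on which $\omega$ is the first
Stiefel--Whitney class of the tautological line bundle. It contributes
$\int_{\PP(TN)}\omega^{2n+1-k}\xi$. Finally, the push-forward of $\omega^{n+i}$
from $\PP(TN)$ to $N$ is $\bar w_i(N)$.
\end{proof}

\begin{thm}
\label{thexamples}
For $n\geq0$, there is a smooth projective real variety $X$ of dimension $n$,
geometrically irreducible if $n\geq1$, with $X(\R)=\varnothing$ and
$\omega^{e(n)-1}\neq0$ in $H^*_G(X(\CC))$.
\end{thm}

\begin{proof}
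If $n+1$ is a power of $2$, then $\omega^{2n}\neq0$ on the anisotropic quadric
of dimension $n$ \cite[Proposition 5.1]{BW}. Otherwise, write
$n+1=m_1+\dots+m_k$, where $k=\alpha(n+1)$ and the $m_i$ are powers of $2$.
Apply Proposition \ref{propsep} to $Y=\prod Y_{m_i}$, $N=\prod N_{m_i}$ and
$\xi=\prod\xi_{m_i}$. If $x_i$ is the generator of $H^1(N_{m_i})$, then
$(1+x_i)^{2m_i}=1$, so $\bar w(N)=\prod(1+x_i)^{m_i-1}$. Hence
\begin{equation}
\label{nonzero}
\int_{X(\CC)/G}\omega^{2n-k}\,\xi_{m_1}\cdots\xi_{m_k}
=\int_N\prod_ix_i^{m_i}=1,
\end{equation}
and $2n-k=e(n)-1$.
\end{proof}

\section{Completeness of the relations}
\label{seccomplete}

We now put together the results of Sections \ref{secforms} and
\ref{secexamples}.

\subsection{Mod \texorpdfstring{$2$}{2} relations}
\label{parmod2}

\begin{proof}[Proof of Theorem \ref{thmod2}]
The implication (i)$\Rightarrow$(ii) is \cite[Theorem 3.2]{BW}, and
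(ii)$\Rightarrow$(iii) is clear. By \eqref{inj} and Corollary \ref{corcount},
the dimension of $H^{\leq2n}/K_n$ in each degree is at most the number of
classes $\omega^es_\pi$ of that degree listed in the theorem. All the assertions
will therefore follow if we show that no nonzero homogeneous linear combination
$P$ of these classes satisfies (iii).

For each $i\geq1$, we choose a smooth projective real variety $W_i$ and an
equivariant class $\zeta_i$ on it with $\int_{W_i(\CC)}s_{(i)}\zeta_i=1$. If
$i+1$ is not a power of $2$, we take $\zeta_i=1$ and, for $W_i$, a suitable
projective space or Milnor hypersurface of dimension $i$ (see \cite[\S16]{MS}).
Otherwise, we take $W_i=\PP^{i+1}$ and the hyperplane class. For a partition
$\pi$, let $W_\pi$ and $\zeta_\pi$ be the corresponding products; note that
$\dim(W_\pi)=\|\pi\|$. By the Whitney formula, if $|\pi'|=|\pi|$, the number
$\int_{W_\pi(\CC)}s_{\pi'}\zeta_\pi$ vanishes unless $\pi'$ refines $\pi$, and
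it equals $1$ if $\pi'=\pi$.

Among the terms $\omega^es_\pi$ of $P$ with $e$ minimal, pick one for which
$\pi$ has the most parts. By Theorem \ref{thexamples}, there is a smooth
projective $X$ of dimension $n-\|\pi\|$ without real points on which
$\omega^e\neq0$. Evaluate $P$ on $X\times W_\pi$, multiply by $\zeta_\pi$, expand
by the Whitney formula, and push forward to $X$. The push-forward of
$s_{\pi'}(W_\pi)\zeta_\pi$ to the point has degree $2|\pi'|-2|\pi|$, so it
vanishes if $|\pi'|<|\pi|$. In view of our choice of $e$ and $\pi$, the result is
$\omega^e\neq0$. Thus $P$ does not vanish on $X\times W_\pi$.
\end{proof}

The equality of dimensions obtained in this proof has the following consequence.

\begin{cor}
\label{coriso}
The injection \eqref{inj} is an isomorphism.
\end{cor}

\subsection{Integral relations}
\label{parint}

Fix $j\in\Z$ and set $\varepsilon=n+j$. One has (see \cite[\S1.1.4]{BW})
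\begin{equation}
\label{bock}
\beta_{\Z(j)}\big(\omega^ec_1^{b_1}c_2^{b_2}\cdots\big)
=\Big(j+e+\sum_iib_i\Big)\,\omega^{e+1}c_1^{b_1}c_2^{b_2}\cdots.
\end{equation}
The reduction of $\beta_{\Z(j)}$ modulo $2$ is the endomorphism
$\beta_j=\Sq^1+j\omega$ of $H$, which has the same kernel. It extends to
$H[\omega^{-1}]$ by the same formula, and
\begin{equation}
\label{bockpole}
\beta_j(\omega^{-1}H)\subset\ker(\beta_j\colon H\to H).
\end{equation}

Let $\phi\colon\Gamma_{k+1}[\omega]\to\Gamma_k[\omega]$ be the morphism of
$\dA$-modules that sends $\iota_{k+1}$ to $(\Sq^1+\varepsilon\omega)\iota_k$.
Suppose that $\lambda$ and $\ell$ correspond under \eqref{lambdaell}. Since
$\Sq^1U=n\omega U$, the form $\lambda\circ\beta_j$ then corresponds to
$\ell\circ(1\otimes\phi)$, whose components are the
$\partial F_\nu:=F_\nu\circ\phi$. The same holds after inverting $\omega$.

Let us compute $\partial$. In terms of symmetric polynomials,
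\[
\phi(y)=\sum_{i=1}^ky(x_1,\dots,x_k,x_i)+\varepsilon\,y(x_1,\dots,x_k,\omega).
\]
The form $\theta_i$ maps an additive polynomial to the sum of its coefficients
of $x,x^2,\dots,x^{2^i}$, and $h$ maps it to the sum of all its coefficients. If
$y=\sum y_{ab}x_1^{2^a}x_2^{2^b}$ is symmetric, then
$y(x,x)=\sum y_{aa}x^{2^{a+1}}$. It follows that $\partial=d+\varepsilon h$,
where $d$ is the derivation given by
\[
dh=h^2,\qquad d\theta_0=0,\qquad
d\theta_i=\theta_{i-1}^2=\mu_i+h\theta_i\quad(i\geq1).
\]
In particular, $\partial^2=0$, $\partial(\cP^m_k)\subset\cP^m_{k+1}$ and
$d\mu_i=h\mu_i$. Therefore
\begin{equation}
\label{dB}
\partial B_{R,A,p}=(\varepsilon+|R|+A+p)\,B_{R,A,p+1}
+\sum_iB_{R+\un_i,\,A-2^i,\,p-1},
\end{equation}
where the sum runs over those $i\geq1$ such that $2^i$ occurs in $A$.

\begin{lem}
\label{lemexact}
Let $k\geq1$, $m\geq0$ and $F\in\cP_k^m$. If $\partial F$ has order $\geq2m+2$,
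there exists $F'\in\cE^m_{k-1}$ such that $F=\partial F'$ on
$\Gamma_k^{\leq2m}$.
\end{lem}

\begin{proof}
We are free to modify $F$ by elements of $\cP^m_k$ that satisfy the conclusion,
such as those of order $>2m$. By \eqref{leading}, $\partial F$ is a sum of terms
$B_{R,A,p}$ with $p\geq2A$. Consider one of them with $A$ maximal. As
$\partial^2F=0$, formula \eqref{dB} shows that $\varepsilon+|R|+A+p$ is even. If
$p>0$, then $p>\alpha(A)$, so $B_{R,A,p-1}$ is defined, and it has order $>2m$.
Adding it to $F$ replaces the chosen term of $\partial F$ by terms with smaller
$A$, which still satisfy $p\geq2A$. By repeating this, we may assume that
$\partial F$ is a sum of terms $B_{R,0,0}=\mu^R$, with $\wt(R)=m+1$ and
$|R|\equiv\varepsilon$ modulo $2$.

For such a term, write $R=R'+\un_i$. Then $\partial(\mu^{R'}\theta_i)=\mu^R$ by
\eqref{dB}. On the other hand, $\mu^{R'}\in\cE^m_{k-1}$ is of type (b), and
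$\partial\mu^{R'}=h\mu^{R'}$ differs from $\mu^{R'}\theta_i$ by
$\mu^{R'}\eta_i$, which has order $2m+2$. So $\mu^{R'}\theta_i$ satisfies the
conclusion, and we may assume that $\partial F=0$.

The complex $(\F[h,\theta_0,\theta_1,\dots],\partial)$ is the tensor product of
$(\F[h],d+\varepsilon h)$ and $(\F[\theta_0,\theta_1,\dots],d)$. The homology of
the first factor is zero or is spanned by $1$. The second factor is the tensor
product of $\F\oplus\F\theta_0$ with the Koszul complex of the regular sequence
$\theta_0^2,\theta_1^2,\dots$ in $\F[\theta_0^2,\theta_1^2,\dots]$. Its homology
is thus spanned by $1$ and $\theta_0$. Hence $F\in\partial(\cP^m_{k-1})$, unless
$m=0$ and $F=\theta_0$, in which case $F$ has order $>2m$. This concludes the
proof, as the restriction to $\Gamma_{k-1}^{\leq2m}$ of any element of
$\cP^m_{k-1}$ lies in $\cE^m_{k-1}$.
\end{proof}

\begin{prop}
\label{propbock}
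Let $k\geq1$ and $P\in H^{2n-k}$. If $\beta_j(P)\in K_n$, then
\[
P\in K_n+\big(H_{(n)}^{2n-2k}\big)\Sq^k+\ker(\beta_j).
\]
\end{prop}

\begin{proof}
Let $\lambda\in V_k$ vanish on the last two summands; we must prove that
$\lambda(P)=0$. By Proposition \ref{propN}~(ii), its components vanish on all
the $y_{0,S}$. So do the basis elements of type (a), while those of type (b)
remain linearly independent on the $y_{0,S}$. The components of $\lambda$ are
therefore restrictions of polynomials $F_\nu\in\cP_k^{n-|\nu|}$. Set $F_\nu=0$
for $|\nu|>n$. By Proposition \ref{propcomp}, the $F_\nu$ define an invariant
form $\tilde\ell$ on $\cT_k[\omega^{-1}]$ that extends $\ell$.

By \eqref{bockpole}, the invariant form $\tilde\ell\circ(1\otimes\phi)$ vanishes
on $\omega^{-1}HU\iota_{k+1}$. As $\omega^{-1}HU$ is stable under $\cA$, it
vanishes on the whole degree $0$ part of $\omega^{-1}\cT_{k+1}$. Consequently,
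$\partial F_\nu$ vanishes on $\Gamma_{k+1}^{\leq2m+1}$, where $m=n-|\nu|$. Lemma
\ref{lemexact} now provides $F'_\nu\in\cE^m_{k-1}$ with
$F_\nu=\partial F'_\nu$ on $\Gamma_k^{\leq2m}$. By Corollary \ref{coriso}, the
$F'_\nu$ are the components of some $\lambda'\in V_{k-1}$. Then
$\lambda=\lambda'\circ\beta_j$, and $\lambda(P)=\lambda'(\beta_j(P))=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thint}]
The implication (i)$\Rightarrow$(ii) is \cite[Theorem 3.8]{BW}, and
(ii)$\Rightarrow$(iii) is clear. Assume (iii). The reduction of $P$ lies in
$K_n$ by Theorem \ref{thmod2}. Let $P_0\in\Z[c_1,c_2,\dots]$ be the part of $P$
that does not involve $\omega$; it is zero if $i$ is odd. If $i$ is even, let
$W$ be a product of complex projective spaces of dimension $i/2$. Applying (iii)
to $W\times\PP_\CC^{n-i/2}$, viewed as a real variety, shows that $P_0$ vanishes
on $W$. Hence $P_0=0$ by \cite[Theorem 16.7]{MS}, and (iv) holds.

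Assume (iv). By \eqref{bock}, we can write $P=\beta_{\Z(j)}(P')$ with
$P'\in H^{i-1}$, and then $\beta_j(P')\in K_n$. Proposition \ref{propbock} and
\eqref{KnZ} show that $P\in K_{\Z(j),n}$.
\end{proof}

\subsection{The powers of \texorpdfstring{$\omega$}{omega}}
\label{paromega}

\begin{proof}[Proof of Theorem \ref{thomega}]
Assertion (ii) is Theorem \ref{thexamples}. If $n+1$ is a power of $2$, then (i)
holds for dimension reasons. Otherwise, set $k=2n-e(n)=\alpha(n+1)-1\geq1$. For
$\lambda\in V_k$, the value $\lambda(\omega^{e(n)})$ is the coefficient of $h^k$
in $F_\varnothing\in\cE_k^n$. Were it nonzero, $h^k$ would be the leading
monomial of $F_\varnothing$, with $A=n+1$ and $0<p<\alpha(A)$. Proposition
\ref{propbasis} rules this out. Thus $\omega^{e(n)}\in K_n$, and (i) follows
from Theorem \ref{thint}, (iv)$\Rightarrow$(ii).
\end{proof}

\section{The level of real function fields}
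\label{seclevel}

A low level gives a rational map to a small anisotropic quadric, which
constrains the powers of $\omega$. We show that the varieties of Section
\ref{secexamples} violate this constraint.

\subsection{Curves in a product with an elliptic curve}

Fix a transcendental real number $0<\tau<1$. Let $E$ be the elliptic curve
$y^2=x(x-1)(x-\tau)$, and let $\xi_E\in H^1_G(E(\CC))$ be the class of the
\'etale double cover defined by $\sqrt x$. Above the oval $0\leq x\leq\tau$ of
$E(\R)$, this cover is connected and consists of real points. So $(E,\xi_E)$ can
play the role of $(Y_1,\xi_1)$ in the proof of Theorem \ref{thexamples}.

The next lemma is an instance of Gabber's degeneration argument \cite{Gabber}.
Statements of this kind underlie the counterexamples to the integral Hodge
conjecture of Benoist and Ottem \cite{BO} and of Colliot-Th\'el\`ene \cite{CT}.

\begin{lem}
\label{lemGabber}
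Let $C$ be a connected smooth projective complex curve, with morphisms
$a\colon C\to Y_{m,\CC}$ and $b\colon C\to E_\CC$. Then
$\int_{C(\CC)}a^*\xi_m\cdot b^*\xi_E=0$.
\end{lem}

\begin{proof}
Assume the contrary. Then $b$ is finite and $b_*a^*\xi_m\cdot\xi_E\neq0$. The
subgroup $H^1(E(\CC))$ of $\CC(E)^*/\CC(E)^{*2}$ consists of the classes of $1$,
$x$, $x-1$ and $x-\tau$, and the cup product on it is alternating. So
$b_*a^*\xi_m$ is the class of $x-1$ or of $x-\tau$.

Extend the $(\tau-1)$-adic valuation of $\overline\Q(\tau)$ to $\CC$, with
residue field $\kappa$. Extend it further to $\CC(x)$ as a Gauss valuation, and
then to $\CC(E)$. As the equation of $E$ reduces to $y^2=x(x-1)^2$, the residue
field of $\CC(E)$ is $\kappa(\sqrt x)$. Composing with the valuation at
$\sqrt x=1$ gives a valuation ring $\mathcal O$ of $\CC(E)$ containing $\Q$. Both
$x-1$ and $x-\tau$ reduce to a uniformizer at $\sqrt x=1$, so neither belongs to
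$\mathcal O^*\cdot\CC(E)^{*2}$.

The integral closure $\mathcal O'$ of $\mathcal O$ in $\CC(C)$ is a finite
intersection of valuation rings, hence a B\'ezout domain
\cite[Theorem 107]{Kaplansky}. Since $Y_m$ is projective over $\Q$, the morphism
$\Spec(\CC(C))\to Y_m$ extends to $\Spec(\mathcal O')$. Since
$\mathrm{Pic}(\mathcal O')=0$, the pull-back of $Z_m\to Y_m$ is given by the
square root of a unit of $\mathcal O'$. The norm of this unit is a unit of
$\mathcal O$ representing $b_*a^*\xi_m$, a contradiction.
\end{proof}

\subsection{Function fields of high level}
\label{parlevel}

\begin{proof}[Proof of Theorem \ref{thlevel}]
The level is unchanged by purely transcendental extensions, so we may assume
that $n=2^r$. Let $X\subset Y_n\times E$ be the hypersurface constructed in the
proof of Theorem \ref{thexamples}. Setting $\xi=\xi_n\xi_E$, we have
$\int_{X(\CC)/G}\omega^{2n-2}\xi=1$ by \eqref{nonzero}. As the level is a power
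of $2$, it suffices to prove that $s(\R(X))>n$.

If $-1$ is a sum of $n$ squares in $\R(X)$, there is a rational map from $X$ to
the anisotropic quadric $Q$ of dimension $n-1$. Resolve it to a morphism
$g\colon X'\to Q$, where $X'\to X$ is birational and $X'$ is smooth and
projective. As $n$ is a power of $2$, the class $\omega^{2n-2}$ is the nonzero
element of $H^{2n-2}(Q(\CC)/G)=\F$ \cite[Proposition 5.1]{BW}. It is thus the
transfer of the class of a point of $Q(\CC)$. Pulling back by $g$, we see that
on $X'(\CC)/G$, the class $\omega^{2n-2}$ is the transfer of the class of an
algebraic $1$-cycle $\gamma$ of $X'_\CC$. By the projection formula,
\[
1=\int_{X'(\CC)/G}\omega^{2n-2}\xi=\int_\gamma\xi.
\]
This contradicts Lemma \ref{lemGabber}, applied to the normalizations of the
components of $\gamma$.
\end{proof}

\subsection{Application to Hilbert's 17th problem}
\label{parH17}

\begin{proof}[Proof of Theorem \ref{thpyth}]
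Suppose first that $n=2^r+1$. Let $X$ be a variety of dimension $2^r$ as in
Theorem \ref{thlevel}. It is birational to the zero locus of an irreducible
polynomial $f\in\R[x_1,\dots,x_n]$. As $\R(X)$ is not formally real, $f$ does
not change sign on $\R^n$ \cite[Theorem 4.5.1]{BCR}. We may assume that
$f\geq0$. By Artin's theorem, we can write $f=g_1^2+\dots+g_p^2$ with
$g_i\in\R(x_1,\dots,x_n)$ and $p=p(\R(x_1,\dots,x_n))$. Say that $g_1$ has the
smallest $f$-adic valuation. The valuation of $f/g_1^2$ is then nonnegative and
odd, hence positive. Reducing the identity
$f/g_1^2=1+\sum_{i\geq2}(g_i/g_1)^2$ modulo $f$ shows that $s(\R(X))\leq p-1$.
Therefore $p\geq2^{r+1}+1=n+2^r$.

By a theorem of Cassels \cite{Cassels}, if an element $f$ of a formally real
field $K$ is not a sum of $q$ squares in $K$, then $f+x^2$ is not a sum of $q+1$
squares in $K(x)$. The general case follows by induction on $n$.
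\end{proof}

\end{document}
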